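\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remarks}{Remarks}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Factorizations for real hyperbolic lattices]{Factorizations of type $\mathrm{II}_1$ and $W^*$-superrigidity of real hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

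\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in the isometry group of the real hyperbolic space of dimension $n\ge4$, and let $\Lambda$ be any countable group. We prove that an irreducible representation of $\Gamma\times\Lambda$ which is factorized by the two group factors comes from an isomorphism $\Gamma\to\Lambda$ and a character; its coupling constant is therefore one. Thus $\Gamma$ is $W^*$-superrigid, the factor $L(\Gamma)$ has trivial fundamental group, and all its automorphisms are determined. In particular, a hyperbolic manifold of finite volume and dimension at least four is determined up to isometry by the von Neumann algebra of its fundamental group.
\end{abstract}

\maketitle

\section{General Setting and Definitions}

Let $\pi$ and $\rho$ be commuting unitary representations of countable groups $\Gamma$ and $\Lambda$ on a separable Hilbert space $\cH$. We write $L(\Gamma)$ for the group von Neumann algebra, $u_\gamma$ for its canonical unitaries, and $\tau$ for the normalized trace of a finite factor.

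\begin{definition*}
The pair $(\pi,\rho)$ is a \emph{regular factorization} if
\begin{enumerate}
\item $\pi$ and $\rho$ extend to faithful normal representations of $L(\Gamma)$ and $L(\Lambda)$;
\item $\pi(\Gamma)''$ and $\rho(\Lambda)''$ are $\mathrm{II}_1$ factors, each the commutant of the other.
\end{enumerate}
Its \emph{coupling constant} is $\dim_{L(\Gamma)}\cH=(\dim_{L(\Lambda)}\cH)^{-1}$.
\end{definition*}

The representation of $\Gamma\times\Lambda$ is then irreducible, and both groups have infinite conjugacy classes (are ICC). A regular factorization with coupling constant $t$ amounts to an isomorphism of $L(\Lambda)$ with the amplification $L(\Gamma)^t$. We call it \emph{standard} if, up to unitary equivalence, $\pi$ is the left regular representation and $\rho(\iota(\gamma))$ is $\chi(\gamma)$ times the right shift by $\gamma$, for an isomorphism $\iota\colon\Gamma\to\Lambda$ and a character $\chi$.

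Fix $n\ge4$ and put $Q=n-1$. On $\R^{n+1}$ take the form $x\cdot y=x_0y_0-\sum_{i\ge1}x_iy_i$. Let
\[
\HH=\{x\cdot x=1,\ x_0>0\},\qquad C=\{v\cdot v=0,\ v_0>0\}
\]
be the hyperbolic space and the light cone, and let $G$ be the isometry group of $\HH$. The invariant measure $dv$ on $C$ is homogeneous of degree $Q$. Let $o=(1,0,\dots,0)$, let $K$ be its stabilizer, and put $|g|=d(o,go)$.

From now on $\Gamma$ is a lattice in $G$; it may be nonuniform and may have torsion. It is finitely generated, its finite-index subgroups have trivial centralizer in $G$, and $\#\{\gamma:|\gamma|\le t\}=O(e^{Qt})$. We use two further results.

\begin{itemize}
\item[(A)] The group $\Gamma$ is \emph{biexact}: the left-right action of $\Gamma\times\Gamma$ on $\beta\Gamma\setminus\Gamma$ is amenable \cite[Ch.~15]{BO}. If $L(\Lambda)\cong L(\Gamma)^t$, then $\Lambda$ is biexact too, and in particular exact \cite{DP}.
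\item[(B)] Every $L(\Gamma)^t$ is strongly solid: the normalizer of a diffuse abelian subalgebra generates an amenable algebra \cite[Theorem~1.4]{PV}.
\end{itemize}

Vershik \cite{V} studied factorizations of irreducible representations by pairs of commuting groups. He asked which pairs can be coupled and which coupling constants can be realized. His examples for lattices in semisimple groups use algebras of functions in addition to the two groups. With the groups alone, one meets the isomorphism problem for group factors. For amenable ICC groups every coupling constant occurs. The same holds for free groups, whose factors have recently been shown to be all isomorphic \cite{OA2}.

The first groups determined by their factors were constructed by Ioana, Popa and Vaes \cite{IPV}, and examples with property (T) by Chifan, Ioana, Osin and Sun \cite{CIOS}. The closest result to ours is that of \cite{OA1}, which classifies finite correspondences for lattices with property (T) over local fields of characteristic zero, including those in $\mathrm{Sp}(n,1)$. Real hyperbolic lattices have the Haagerup property and fall outside that class. Their rigidity for integrable measure equivalence was proved by Bader, Furman and Sauer \cite{BFS}.

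Several ideas below are borrowed. The doubling in Section~2 is the comultiplication of \cite{IPV}, viewed as a coupling in the sense of \cite{IPR}; its model is Furman's argument \cite{F}. Operator-valued boundary maps with heights appear in \cite{OA1}, as does the recovery of the group from commutation in a common tensor factor. The relation between decay and cohomology in Section~3 is due to Shalom \cite{S}, and Lemma~\ref{irr} is a version of the Cowling--Steger theorem \cite{CS}. Section~6 is in the spirit of Goswami's theorem on the absence of quantum symmetries of connected manifolds \cite{G}. The main new step is in Section~4, where property (T) is replaced by the vanishing of first cohomology for rapidly decaying representations. Sections~5 and~6 then turn the resulting estimate into an isometry by harmonic analysis on the light cone.

\section{A Rigidity Theorem for Factorizations}

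\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in the isometry group of real hyperbolic $n$-space, $n\ge4$, and let $\Lambda$ be a countable group. Then the following assertions hold.

\textup{1.} Every regular factorization of $\Gamma\times\Lambda$ is standard. In particular, its coupling constant is one.

\textup{2.} If $\Theta\colon L(\Lambda)\to L(\Gamma)^t$ is an isomorphism, then $t=1$ and
\[
\Theta(u_{\iota(\gamma)})=\chi(\gamma)\,u\,u_\gamma u^*\qquad(\gamma\in\Gamma)
\]
for an isomorphism $\iota\colon\Gamma\to\Lambda$, a character $\chi$, and a unitary $u\in L(\Gamma)$.

\textup{3.} The factor $L(\Gamma)$ has trivial fundamental group, and its outer automorphism group is $\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma)$.
\end{theorem}

Fix a regular factorization. We eliminate the unknown group by forming a dual pair of actions of $\Gamma$. On $\cH_2=\cH\otimes\cH$ put
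\[
\cM=(\rho\otimes\rho)(\Lambda)',\quad w_\gamma=\pi(\gamma)\otimes1,\quad
\sigma_\gamma=\Ad w_\gamma,\quad \sigma'_\delta=\Ad(1\otimes\pi(\delta)).
\]
The flip belongs to $\cM$ and exchanges the commuting actions $\sigma$ and $\sigma'$. Let $N$ be the fixed algebra of $\sigma'$; it contains $M=\{w_\gamma\}''\cong L(\Gamma)$. A projection is \emph{fundamental} for an action if its translates add up to $1$. Let $\cB$ be the cone of all $T\in\cM_+$ for which $\sum_\gamma\sigma_\gamma(T)$ and $\sum_\delta\sigma'_\delta(T)$ are both bounded.

\begin{lemma}\label{double}
\textup{1.} The inclusion $M\subset N$ is the reduction, by a projection of the smaller algebra, of the diagonal inclusion $M_k(L(\Lambda))\subset M_k(L(\Lambda\times\Lambda))$. In particular, $M'\cap N=\C$.

\textup{2.} We have $\cM=P\ovt B(\ell^2\Gamma)$, where $P$ is a finite amplification of $L(\Gamma)$ and $1\otimes\pi$ acts by right shifts. Thus $N=P\ovt L(\Gamma)$, and $\sigma'$ has the fundamental projection $e=1\otimes e_{1,1}$. We normalize the trace of $\cM$ by $\Tr e=1$.

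\textup{3.} $\cB\ne0$.
\end{lemma}

\begin{proof}
Write $\cH=p(\C^k\otimes\ell^2\Lambda)$, where $p\in M_k(L(\Lambda))$ and $\rho$ acts by right shifts. Then $\pi(\Gamma)''=pM_k(L(\Lambda))p$.

The algebra $N$ consists of the elements of $B(\cH)\ovt\rho(\Lambda)''$ commuting with $\rho\otimes\rho$. To compute it we may replace the second copy of $\cH$ by $\ell^2\Lambda$. It becomes a corner of the matrices over the commutant, on $\ell^2(\Lambda\times\Lambda)$, of the diagonal right shifts and of the left shifts of the second variable. In the coordinates $(a,ab^{-1})$ these are all the right shifts, while left shifts of $a$ become diagonal. This gives assertion 1, since $\Lambda$ is ICC.

Call $\xi\in\cH$ bounded if $c=|\xi\rangle\langle\xi|$ has bounded orbit sums under each of the two groups. The projections of the basis vectors of $\C^k\otimes\ell^2\Lambda$ are bounded, and they form a total set. For bounded $\xi,\xi'$ the function $\ip{\rho(\lambda)\xi,\xi}\ip{\rho(\lambda)\pi(\delta)\xi',\xi'}$ is square summable on $\Lambda\times\Gamma$. So $\cH_2$ is a normal module over the factor $L(\Lambda)\ovt L(\Gamma)$, with finite commutant $N$. Such modules are classified by their dimension. Hence $\cH_2\cong\cH_0\otimes\ell^2\Gamma$ for an $L(\Lambda)$-module $\cH_0$ of finite dimension, which is assertion 2. Finally, $\sum_\lambda\Ad(\rho(\lambda)\otimes\rho(\lambda))(c\otimes c)\in\cB$.
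\end{proof}

Sections 3--6 prove that this noncommutative pair of actions always contains the classical pair of left and right shifts on $G$.

\begin{theorem}\label{taut}
There is a projection-valued measure $E$ on $G$, with values in $\cM$ and $E(G)=1$, such that $\sigma_\gamma\sigma'_\delta E(S)=E(\delta S\gamma^{-1})$ for all Borel sets $S$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} from Theorem~\ref{taut}]
First we show that $E$ is atomic. Let $D$ be a Borel fundamental domain for the left action of $\Gamma$ on $G$. The projection $e'=E(D)$ is fundamental for $\sigma'$. It has trace one, because
\[
\Tr e'=\sum_\delta\Tr(e'\sigma'_\delta e)=\sum_\delta\Tr(\sigma'_{\delta^{-1}}(e')e)=\Tr e .
\]
Let $\mathcal Q$ be the algebra generated by $E$ and $\pi(\Gamma)\otimes\pi(\Gamma)$. The corner $e'\mathcal Qe'$ is generated by the abelian algebra $\{E(S):S\subset D\}''$ and the unitaries
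\[
\sum_\delta E(D\cap\delta D\gamma^{-1})\,\pi(\gamma)\otimes\pi(\delta)\qquad(\gamma\in\Gamma),
\]
which normalize it. Suppose $E$ has no atom. Then this corner is amenable by (B). Hence so are $\mathcal Q$ and $\mathcal Q'$. But $\mathcal Q'$ lies in the finite algebra $\rho(\Lambda)''\ovt\rho(\Lambda)''$ and contains the nonamenable algebra $(\rho\otimes\rho)(\Lambda)''$, a contradiction.

Since $M'\cap N=\C$, the measure $E$ is carried by a single double coset. Each atom $q^g=E(\{g\})$ has orthogonal $\sigma'$-translates, hence finite trace. The atoms have equal traces, so finitely many of them lie in $D$. Therefore each atom $g$ commensurates $\Gamma$, and $q^g$ is fixed by the pairs $(\gamma,g\gamma g^{-1})$ with $\gamma$ in a subgroup of finite index.

The trace on the commutant of $\rho^{\otimes j}$ is, up to a scalar, the partial trace over all tensor factors but one, followed by $\tau$. Either partial trace of $q^g$ is an integrable operator affiliated with $\pi(\Gamma)''$ and commuting with a finite-index subgroup. So it is a finite scalar.

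It follows that on $\cH^{\otimes3}$ the operator $Z=q^{g'}_{13}q^g_{12}$ satisfies $\Tr Z^*Z<\infty$. It is fixed by the triples $(\gamma,g\gamma g^{-1},g'\gamma g'^{-1})$ with $\gamma$ in a finite-index subgroup. The summable function $f\mapsto\|q^f_{12}Z\|_2^2$ is then invariant under $f\mapsto g\gamma g^{-1}f\gamma^{-1}$. The only finite orbit of this action is $\{g\}$. Thus $Z=q^g_{12}Z$ is self-adjoint, that is, $q^g_{12}$ and $q^{g'}_{13}$ commute.

Consequently the slices $(\mathrm{id}\otimes\omega)(q^g)$, $\omega\in B(\cH)_*$, generate an abelian algebra on $\cH$. It is invariant under $\Gamma\times\Lambda$ and contains a nonzero trace class operator. So it has a minimal projection of finite rank $d$. By irreducibility, the translates of this projection add up to $1$. Hence $\cH$ is induced from a $d$-dimensional representation of its stabilizer $L\subset\Gamma\times\Lambda$.

The groups $L\cap\Gamma$ and $L\cap\Lambda$ are finite, since $\pi$ and $\rho$ are mixing. The projections $\Gamma_0$ and $\Lambda_0$ of $L$ have finite index, since $\cH$ has finite dimension over both factors. The ICC property now forces $L\cap\Gamma=L\cap\Lambda=\{1\}$. The two dimensions of $\cH$ are therefore $d[\Lambda:\Lambda_0]$ and $d[\Gamma:\Gamma_0]$. Their product is one, so $d=1$ and $L$ is the graph of an isomorphism $\Gamma\to\Lambda$. This proves assertion 1.

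Given $\Theta$, assertion 1 gives $t=1$. It also gives a trace vector $z\in L^2(L(\Gamma))$ with $u_\gamma z\,\Theta(u_{\iota(\gamma)})^*\in\mathbb Tz$. A trace vector is a unitary, and assertion 2 follows with $u=z^*$. Finally, suppose $u_\gamma\mapsto\chi(\gamma)u_{\iota(\gamma)}$ is inner. By the ICC property the implementing unitary has a single nonzero Fourier coefficient, so $\iota$ is inner and $\chi=1$. This gives assertion 3.
\end{proof}

\begin{remarks}
1. By Mostow--Prasad rigidity, a hyperbolic manifold or orbifold of finite volume and dimension at least four is determined up to isometry by the factor of its fundamental group. By assertion 3, the group $\Out(L(\Gamma))$ is a compact Lie group.

2. The theorem is false for $n=2$, where free groups are lattices. Our proof does not cover $n=3$, since Lemma~\ref{tight} uses the strict inequality $Q/2>1$.
\end{remarks}

\section{Decay of Representations of the Lattice}

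For $s\ge0$ the kernel $(x\cdot y)^{-s}$ is positive definite on $\HH$; to see this, expand it as a power series in the coordinates $x_i/x_0$. Let $\varpi_s$ be the corresponding representation of $G$. It has a real structure and is spanned by unit vectors $\xi_s(x)$. Induction will always be from $\Gamma$ to $G$, and \emph{tempered} means weakly contained in the regular representation.

\begin{definition*}
Let $0<\Delta\le Q/2$. A unitary representation $\mathcal V$ of $\Gamma$ has \emph{decay} $\Delta$ if $\Ind\mathcal V\otimes\varpi_r$ is tempered for every $r>Q/2-\Delta$.
\end{definition*}

This property passes to direct sums and to weakly contained representations, in particular to ultraproducts. Tempered representations have decay $Q/2$. The $K$-finite coefficients of a tempered representation of $G$ are $O((1+|g|)e^{-Q|g|/2})$ \cite{CHH}. Tensoring with $\xi_r(o)$, we see that decay $\Delta$ implies
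\begin{equation}\label{kfin}
\ip{gu,v}=O(e^{-\Delta'|g|})\qquad\text{for $\Delta'<\Delta$ and $K$-finite $u,v\in\Ind\mathcal V$.}
\end{equation}
In particular, $\mathcal V$ has no invariant vectors.

For $f\in C_c(G)$ and $y\in\mathcal V$, put $y_f(g)=\sum_\gamma f(g\gamma)\,\gamma y$. These vectors are total in $\Ind\mathcal V$, and
\[
\ip{gy_f,y_f}=\sum_\gamma\ip{\gamma y,y}\int_Gf(g^{-1}x\gamma)\overline{f(x)}\,dx .
\]
The integral is $O(e^{-Q|g|})$ and vanishes unless $|\gamma|-|g|$ is bounded. Hence
\begin{equation}\label{ind}
|\ip{gy_f,y_f}|\le c_fe^{-Q|g|}\sum_{||\gamma|-|g||\le R_f}|\ip{\gamma y,y}| .
\end{equation}
If $f\ge0$ is bi-$K$-invariant and equals $1$ on a large ball, the integral is also at least $ce^{-Q|g|}$ whenever $||\gamma|-|g||\le1$.

\begin{lemma}\label{decay}
\textup{1.} Suppose that $\sum_\gamma|\ip{\gamma y,y}|e^{-q|\gamma|}<\infty$ for all $q>Q-\Delta$ and all $y$ in a total set. Then $\mathcal V$ has decay $\Delta$.

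\textup{2.} Suppose that \eqref{kfin} holds for $K$-fixed vectors, and that $\ip{\gamma y,y}\ge0$ for all $\gamma$. Then this series converges for all $q>Q-\Delta$.

\textup{3.} If $\mathcal V$ has decay $\Delta>1$, then $H^1(\Gamma,\mathcal V)=0$.
\end{lemma}

\begin{proof}
In assertion 1, the vectors $y_f\otimes\xi_r(x)$ have square integrable coefficients by \eqref{ind}. Assertion 2 follows from the lower bound on the integral.

For assertion 3, lattices in $G$ are $L^2$-integrable when $n\ge4$ \cite[Theorem~3.6]{S}. So an affine isometric action of $\Gamma$ induces an affine isometric action of $G$ on $\Ind\mathcal V$, and a fixed point of the latter gives one of the former. Choose a smooth equivariant map $b$ from $\HH$ to the induced affine space. By \eqref{kfin} the Laplacian is invertible on the $K$-fixed vectors of $\Ind\mathcal V$. We may thus move $b(o)$ so that $b$ is harmonic.

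The image of $db(o)$ consists of $K$-finite vectors. For $K$-finite $v$, the harmonic function $\ip{b(\cdot)-b(o),v}$ therefore has gradient $O(e^{-\Delta't})$ on the sphere of radius $t$, with $\Delta'>1$. This sphere has intrinsic diameter $O(e^t)$, so the oscillation on it tends to zero. By the maximum principle the function is constant. Hence $b$ is constant.
\end{proof}

Let $\kappa$ be the representation of $G$ on $L^2(C)$. It commutes with the unitary dilations $D_rf(v)=r^{Q/2}f(rv)$. Diagonalizing these gives $\kappa=\int_\R^\oplus\kappa_\theta\,d\theta$. Here $\kappa_\theta$ is the irreducible spherical principal series, and $\kappa_\theta\cong\kappa_{\theta'}$ only for $\theta'=\pm\theta$. Bounded functions of $\theta$ will be called \emph{multipliers}. The commutant of $\kappa(G)$ is generated by the multipliers and the unitary Knapp--Stein operator $I$, which satisfies $ID_r=D_r^{-1}I$.

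\begin{lemma}\label{irr}
Suppose that $X\in N\ovt B(L^2(C))$ commutes with the dilations and is fixed by all $\sigma_\gamma\otimes\Ad\kappa(\gamma)$. Then $X$ is a multiplier. If $X$ also belongs to $N\ovt L^\infty(C)$, then it is a scalar. The same holds with $\sigma$ and $\sigma'$ exchanged.
\end{lemma}

\begin{proof}
Write $X=\int^\oplus X_\theta\,d\theta$. For almost every $\theta\ne0$, the map
\[
v\mapsto\bigl(g\mapsto\kappa_\theta(g)X_\theta(1\otimes\kappa_\theta(g)^{-1}v)\bigr)
\]
intertwines $\kappa_\theta$ with $\Ind L^2(N)\otimes\kappa_\theta$. It suffices to show that its image lies in $1\otimes\kappa_\theta$, for then $X_\theta$ is scalar by Schur's lemma.

By Lemma~\ref{double} and the Howe--Moore theorem, $\Ind L^2(N)$ is the sum of the constants, a multiple of the orientation character, and a representation $\mathcal W$ whose coefficients vanish at infinity. The twist of $\kappa_\theta$ by the orientation character has no $K$-fixed vector. It remains to show that the tempered representation $\mathcal W\otimes\kappa_\theta$ contains no copy of $\kappa_\theta$.

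Let $\varphi_\theta$ be the spherical function, and put $\Omega_T=T^{-1}\int_{|g|\le T}\varphi_\theta(g)\,g\,dg$ for $T\ge1$. The numbers $T^{-1}\int_{|g|\le T}\varphi_\theta\varphi_{\theta'}$ are bounded uniformly in $T$ and in real $\theta'$. For $|\theta'|\ge|\theta|/2$ this holds because both functions are uniformly $O(e^{-Q|g|/2})$. For smaller $|\theta'|$ use Green's formula and the bound $O((1+|g|)e^{-Q|g|/2})$ for $\varphi_{\theta'}$ and its gradient. So the $\Omega_T$ are uniformly bounded on tempered representations.

On the spherical vector of $\kappa_\theta$ they tend to a positive scalar. On $\mathcal W\otimes\kappa_\theta$ they tend weakly to zero, since the coefficients of elementary tensors with $K$-finite second factor are $o(e^{-Q|g|/2})$. This proves the first assertion. A multiplier commuting with $L^\infty(C)$ is scalar, and the last assertion follows by the flip.
\end{proof}

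\section{Comparison of the Two Distance Functions}

\subsection{Bimodules and a convex set}
For $T\in\cB$ we have $\Tr T<\infty$. Hence the nonnegative matrix
\[
\mu_T(\gamma,\delta)=\Tr\bigl(\sigma_\gamma(T)\,\sigma'_{\delta^{-1}}(T)\bigr)
\]
has bounded row and column sums. Our aim is to show that a definite part of its mass lies where $|\gamma|-|\delta|$ is bounded.

Call $x\in N$ \emph{good} if $xex^*\in\cB$, and write $\mu_x=\mu_{xex^*}$. Let $x_\delta\in P\otimes u_\delta$ denote the Fourier components of $x\in N=P\ovt L(\Gamma)$. Then
\[
\mu_x(\gamma,\delta)=\|(x^*w_\gamma x)_\delta\|_2^2 .
\]

Good elements are dense in $L^2(N)$. Indeed, $\{X:X^*X\in\cB\}$ is a nonzero left ideal of $\cM$, invariant under both actions. It is weakly dense because $M'\cap N=\C$. For $X$ in this ideal, $x=\sum_\delta\sigma'_\delta(X^*e)$ is a good element of $N$ with $xe=X^*e$. Finally, $x\mapsto xe$ identifies $L^2(N)$ with $L^2(\cM)e$.

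For a representation $\varpi$ of $\Gamma$, make $F(\varpi)=L^2(N)\otimes\varpi$ an $N$-bimodule by
\[
x_\delta(z\otimes v)x'=x_\delta zx'\otimes\varpi(\delta)v .
\]
Let $\Gamma$ act on it by $\gamma y=w_\gamma yw_\gamma^*$. We have $F(\varpi)\otimes_NF(\varpi')=F(\varpi\otimes\varpi')$. If $\varpi$ has a real structure, there is an antiunitary involution $J$ sending $x(1\otimes v)x'$ to $x'^*(1\otimes\bar v)x^*$. The vectors $y=x(1\otimes v)x'^*$ with $x,x'$ good are total, and
\begin{equation}\label{coef}
\begin{aligned}
\ip{\gamma y,y}&=\sum_\delta\ip{\varpi(\delta)v,v}\,\ip{(x^*w_\gamma x)_\delta,(x'^*w_\gamma x')_\delta},\\
|\ip{\gamma y,y}|&\le\sum_\delta|\ip{\varpi(\delta)v,v}|\,(\mu_x+\mu_{x'})(\gamma,\delta).
\end{aligned}
\end{equation}
Put $F_s=F(\varpi_s)$ and $\eta_s=1\otimes\xi_s(o)$. As $s\to0$, we have $\|x\eta_s-\eta_sx\|\to0$ for each $x\in N$.

Let $\cR$ be the set of $(s,q)\in[0,\infty)^2$ such that
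\[
\sum_{\gamma,\delta}\mu_x(\gamma,\delta)\,e^{-s|\delta|-q|\gamma|}<\infty\qquad\text{for every good }x .
\]
It is convex by H\"older's inequality. It contains $(Q+\varepsilon,0)$ and $(0,Q+\varepsilon)$, hence all points with $s+q>Q$. By \eqref{coef} and Lemma~\ref{decay}, $F_s$ has positive decay for $s>0$, and so has no invariant vectors.

\subsection{Ultraproducts}
Fix a free ultrafilter $\omega$ and a sequence $s_k\to0$, $s_k\ge0$. Let $\cF$ be the Hilbert space ultraproduct of the $F_{s_k}$, and let $\eta=(\eta_{s_k})$. The map $x\mapsto\eta x=x\eta$ embeds $L^2(N)$ equivariantly in $\cF$.

\begin{lemma}\label{ultra}
If $(1,q)\in\cR$ and $Q/2\le q<Q$, then $\cF\ominus\eta L^2(N)$ has decay $\Delta=Q-q$.
\end{lemma}

\begin{proof}
Let $\mathcal J_N$ be the ideal of bounded sequences in $N$ with $\lim_\omega\|x_k\|_2=0$. In an ultraproduct of $N$-bimodules, call a vector \emph{left $N$-regular} if $\mathcal J_N$ annihilates it on the left. Call it \emph{left $N$-singular} if it is orthogonal to all such vectors, that is, if it lies in the closed span of the left multiples by $\mathcal J_N$. Define the right notions, and those for $M$, in the same way. The corresponding projections commute with each other and with $\Gamma$.

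The \emph{left density} of $y_k$ is the $a_k\in L^1(N)_+$ with $\ip{xy_k,y_k}=\tau(xa_k)$. Cutting by spectral projections shows that $y$ is left singular if and only if $\|a_k^{1/2}\|_1\to0$, and left regular if and only if the $a_k$ are uniformly integrable along $\omega$. In the first case $(a_k^{1/2})$ is weakly null in $L^2(N)$. In the second case the vector state of $y$ on $N$ is normal. In the ultrapower of $L^2(N)$, left and right $N$-regularity coincide, because $zz^*$ and $z^*z$ have the same distribution.

\smallskip
\emph{Step 1: two tempered representations.}
The weakly null vectors in the ultrapower of $\ell^2\Gamma$ carry a covariant representation of $C(\beta\Gamma\setminus\Gamma)$. By (A), conjugation by $\Gamma$ is tempered on them.

Next we claim that $\Gamma$ is tempered on those weakly null vectors in the ultrapower of $L^2(N)$ which are $M$-regular on both sides. By Lemma~\ref{double} we may work in the ultrapower of $\C^{k^2}\otimes\ell^2(\Lambda^2)$, where $\Lambda\times\Lambda$ acts by diagonal left and right shifts. The space $\beta(\Lambda^2)\setminus\Lambda^2$ is the union of two closed invariant sets, each mapping equivariantly to $\beta\Lambda\setminus\Lambda$. By (A), the representation of $\Lambda\times\Lambda$ on weakly null vectors is therefore tempered.

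On the part where both actions are normal, we obtain an $L(\Lambda)$-bimodule which is continuous for the minimal tensor norm on $C^*_r(\Lambda)\odot C^*_r(\Lambda)^{\mathrm{op}}$. As $\Lambda$ is exact, this continuity extends to $L(\Lambda)\odot L(\Lambda)^{\mathrm{op}}$ by local reflexivity \cite[Lemma~9.2.9]{BO}. The corner of this bimodule is thus an $M$-bimodule weakly contained in $L^2(M)\otimes L^2(M)$. The claim follows.

\smallskip
\emph{Step 2: vectors which are $N$-regular on both sides.}
Here we treat both $\varpi=\varpi_{s_k}$ and $\varpi=\varpi_{s_k}\otimes\varpi_{s_k}$. In the second case $\eta$ stands for $\eta\otimes\eta$.

For $x,x'$ in a compact subset of $\HH$, the Cartan decomposition gives
\[
\delta x\cdot x'=e^{|\delta|}\,a_\delta(x)\,a'_\delta(x')\,\bigl(1+O(e^{-|\delta|})\bigr),
\]
with $a_\delta,a'_\delta$ bounded above and below. Coefficients of $\wedge^2\varpi$ are $2\times2$ determinants, in which the main terms cancel. So they are $O(e^{-|\delta|})$ for a total set of vectors. By \eqref{coef} and Lemma~\ref{decay}, each $F(\wedge^2\varpi)$ has decay $\Delta$, and so does their ultraproduct.

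For $y\in F(\varpi)$, let $Wy\in F(\wedge^2\varpi)$ be the antisymmetric part of $\eta\otimes_Ny$. Let $Ry=\ip{\eta,y}_N\in L^2(N)$, where the bracket is the right $N$-valued inner product. If $\eta=1\otimes\xi$, then $\eta\otimes_Ny$ is obtained from $y$ by inserting the tensor factor $\xi$. Therefore
\[
\|y\|^2=\|Ry\|^2+2\|Wy\|^2 .
\]

In the ultraproduct, both maps are equivariant on vectors regular on both sides. Indeed, put $d=\gamma\eta-\eta$, so that $\ip{d,d}_N\in\mathcal J_N$. The defect of $W$ is at most $\|d\otimes_N\gamma y\|$, which vanishes by left regularity. The defect of $R$ is $\ip{d,\gamma y}_N$. It is right regular and tends to zero in $L^1$, so it vanishes too.

If $y\perp\eta L^2(N)$, then $Ry$ is weakly null and regular, and Step 1 applies to it. Hence the regular vectors orthogonal to $\eta L^2(N)$ form a representation with decay $\Delta$.

\smallskip
\emph{Step 3: the remaining vectors.}
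Let two semifinite algebras act on the left and on the right of a Hilbert space, and let a vector $y$ have densities $A$ and $B$ in them. The Cauchy--Schwarz inequality bounds $|\ip{xyz,y}|$ by each of
\[
\|xA^{1/2}\|_2\|zB^{1/2}\|_2\qquad\text{and}\qquad\|A^{1/2}x\|_2\|B^{1/2}z\|_2 .
\]
Apply the three lines theorem to $A^\zeta xA^{-\zeta}$ and $B^\zeta zB^{-\zeta}$, $|\operatorname{Re}\zeta|\le1/4$, after cutting by spectral projections. This gives the bound $\|A^{1/4}xA^{1/4}\|_2\|B^{1/4}zB^{1/4}\|_2$, an inequality familiar from quantum information theory \cite{Be}. If both algebras contain the $w_\gamma$, we get
\begin{equation}\label{kms}
|\ip{\gamma y,y}|\le\tfrac12\ip{\gamma A^{1/2},A^{1/2}}+\tfrac12\ip{\gamma B^{1/2},B^{1/2}},
\end{equation}
and both terms on the right are nonnegative.

Decompose $\cF$ by all the projections above. Take $y$ in a summand which is not $N$-regular on both sides. We choose the left algebra so that $(A_k^{1/2})$ lies in a representation with decay $\Delta$. There are three cases.

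If $y$ is left $M$-singular, take $M$ and use the first part of Step 1.

If $y$ is left $N$-singular and left $M$-regular, take $N$. Then $(A_k^{1/2})$ is weakly null and $M$-regular on both sides, so the second part of Step 1 applies.

If $y$ is left $N$-regular, it is right $N$-singular. Take the commutant of the right action of $N$, with its canonical trace. Its $L^2$-space is $F_{s_k}\otimes_N\overline{F_{s_k}}\cong F(\varpi_{s_k}\otimes\varpi_{s_k})$, and $\eta\otimes\eta$ corresponds to a projection. Both $N$-densities of $A_k^{1/2}$ equal the left density of $y_k$, so this vector is regular on both sides. The nonzero part of $A_k$ has the same distribution as that of the right $N$-density of $y_k$. Hence $\|A_k^{1/2}\|_1\to0$, so $(A_k^{1/2})\perp(\eta\otimes\eta)L^2(N)$, and Step 2 applies.

Using $J$, choose the right algebra in the same way. By \eqref{kms} and assertions 2 and 1 of Lemma~\ref{decay}, the summand has decay $\Delta$.
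\end{proof}

The hypothesis of the lemma holds for $Q-1<q<Q$. Thus \emph{the only invariant vectors of $\cF$ are the multiples of $\eta$}. Taking $s_k=0$, we see that $L^2(N)\ominus\C$ has a spectral gap.

\subsection{The main estimate}

\begin{lemma}\label{tight}
There are $T\in\cB$ and $c,R>0$ such that, for all large $t$,
\[
\sum_{||\gamma|-t|\le R}\ \sum_{||\delta|-t|\le R}\mu_T(\gamma,\delta)\ge ce^{Qt}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: $(1,q)\notin\cR$ for $q<Q-1$.}
Suppose otherwise. Since $Q-1>Q/2$, we may assume $Q/2\le q<Q-1$. Take $s_k>0$ tending to zero. By Lemmas~\ref{ultra} and~\ref{decay},
\begin{equation}\label{h1}
H^1(\Gamma,\cF\ominus\eta L^2(N))=0 .
\end{equation}
Let $S$ be a finite symmetric generating set. Put $L=(2|S|)^{-1}\sum_{\gamma\in S}(1-\gamma)$ and $\mathcal E(y)=\ip{Ly,y}$. Then $0\le L\le1$, so
\[
\mathcal E((1-L)y)\le\mathcal E(y)-\|Ly\|^2,\qquad\|Ly\|\le\mathcal E(y)^{1/2}.
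\]
Put $c_k=\mathcal E(\eta_{s_k})^{1/8}$. Apply $1-L$ repeatedly to $\eta_{s_k}$, and stop at the first vector $y_k$ with $\|Ly_k\|^2<c_k^2\mathcal E(y_k)$. Until then the energy decreases at each step by the factor $1-c_k^2$. The total displacement is therefore at most $2c_k^2$. For large $k$ the process stops, since $F_{s_k}$ has no invariant vectors.

Thus $(y_k)=\eta$ in $\cF$. With $\varepsilon_k=\mathcal E(y_k)^{1/2}$, the formula $b(\gamma)=((\gamma y_k-y_k)/\varepsilon_k)$ defines a nonzero cocycle in $\cF$. It is harmonic: $\sum_{\gamma\in S}b(\gamma)=0$.

Its component in $\eta L^2(N)$ is a coboundary. To see this, note that $y_k$ is a convex combination of translates of $\eta_{s_k}$. So $Jy_k=y_k$, and $a_k=\ip{y_k,y_k}_N$ satisfies $a_k\le1$ and $\|\gamma a_k-a_k\|_2\le2\|\gamma y_k-y_k\|$. By the spectral gap, $(a_k-\tau(a_k))/2\varepsilon_k$ is bounded in $L^2(N)$. Let $z$ be its weak limit. For self-adjoint $x\in N$, expand $\tau((\gamma a_k-a_k)x)$ to first order in $\varepsilon_k$. This gives
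\[
\ip{\gamma z-z,x}=\operatorname{Re}\ip{b(\gamma),\eta x}=\ip{b(\gamma),\eta x},
\]
the last equality holding because $J$ fixes $b(\gamma)$ and $\eta x$. Together with \eqref{h1}, this shows that $b$ is a coboundary. A harmonic coboundary is zero, a contradiction.

\smallskip
\emph{Step 2: convexity.}
If $s<1$ and $s+q<Q$, then $(s,q)\notin\cR$. Otherwise, for small $\varepsilon$, the segment from $(s,q)$ to $(Q+\varepsilon,0)$ would contain a point excluded by Step 1.

\smallskip
\emph{Step 3: an eigenvalue.}
The $K$-fixed vectors of $\Ind F_s$ are the equivariant maps $\HH\to F_s$ which are square integrable modulo $\Gamma$. Let $\mathcal L_s\ge0$ be their Laplacian. We claim that for some $\varepsilon_0\in(0,Q^2/4)$ and all small $s$, its spectral projection for $[0,\varepsilon_0]$ has rank at most one.

Indeed, let $s_k\to0$ and let $f_k$ be unit vectors with energy tending to zero. Zero is a simple isolated eigenvalue of the Laplacian of $\Gamma\backslash\HH$. So the functions $\|f_k(\cdot)\|$ converge in $L^2$ to a constant. By the Poincar\'e inequality on balls, $f_k$ is asymptotically a constant map. Its value is an invariant vector of $\cF$, hence a multiple of $\eta$. Two such sequences cannot be orthogonal, which proves the claim.

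Fix a small $s\in(0,1)$ with $s(Q-s)<\varepsilon_0$. Recall that the spherical function with eigenvalue $r(Q-r)$, $0\le r<Q/2$, is comparable to $e^{-r|g|}$ and dominates those with larger eigenvalues. Suppose that the spectrum of $\mathcal L_s$ lay strictly above $s(Q-s)$. Then \eqref{kfin} would hold for $K$-fixed vectors with some $\Delta>s$. For good $x$, the vector $x\eta_sx^*$ has the nonnegative coefficient $\sum_\delta\mu_x(\gamma,\delta)(\cosh|\delta|)^{-s}$. Lemma~\ref{decay} would give $(s,q)\in\cR$ for some $q<Q-s$, contrary to Step 2.

So $\mathcal L_s$ has an eigenvalue $r(Q-r)$ with $r\le s$, and the rest of its spectrum lies in $[\varepsilon_0,\infty)$. The eigenvector is not orthogonal to some $y_f$, where $f$ is left $K$-invariant and $y=x(1\otimes\xi_s(p))x'^*$ with $p\in\HH$ and $x,x'$ good. Hence $\ip{gy_f,y_f}\ge ce^{-s|g|}$ for large $|g|$. Put $T=xex^*+x'ex'^*$. By \eqref{ind} and \eqref{coef},
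\[
\sum_{||\gamma|-t|\le R_f}\ \sum_\delta\mu_T(\gamma,\delta)\,e^{s(t-|\delta|)}\ge c'e^{Qt}.
\]
The terms with $|\delta|>t+R$ contribute $O(e^{Qt-sR})$, since row sums are bounded. Those with $|\delta|<t-R$ contribute $O(e^{Qt-(Q-s)R})$, since column sums are bounded. It remains to take $R$ large.
\end{proof}

\section{Operator-valued Maps of the Light Cone}

All our algebras have separable predual. A normal positive map $\alpha\colon L^\infty(C)\to L^\infty(C;\cM)$ therefore disintegrates into maps $\alpha_v$, and identities between fields are understood almost everywhere. We write $m_f$ for multiplication by $f$. A \emph{sector} is a dilation-invariant subset of $C$.

\subsection{Construction of a homomorphism}

\begin{lemma}\label{cone}
There is a normal unital $*$-homomorphism $\alpha\colon L^\infty(C)\to L^\infty(C;\cM)$ such that
\begin{equation}\label{equiv}
\sigma_\gamma\alpha_v(f)=\alpha_{\gamma v}(f),\quad
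\sigma'_\delta\alpha_v(f)=\alpha_v(f\circ\delta^{-1}),\quad
\alpha_{rv}(f)=\alpha_v(f(r\,\cdot)),
\end{equation}
and $\int\alpha_v(f)\,dv=\int f\,dv$ for $f\ge0$.
\end{lemma}

\begin{proof}
Take $T$ from Lemma~\ref{tight}. For $f,g\in C_c(\R^{n+1}\setminus0)$ consider
\[
e^{-Qt}\sum_{\gamma,\delta}f(e^{-t}\gamma o)\,g(e^{-t}\delta o)\,\sigma_\gamma\sigma'_\delta(T).
\]
These operators are bounded uniformly in $t\ge0$. Apply an invariant mean in $t$, in the weak$^*$ topology. As in the Patterson--Sullivan construction, we obtain a positive $\cM$-valued measure on $C\times C$. It is $\Gamma\times\Gamma$-equivariant and homogeneous of degree $Q$. It is nonzero, as one sees by pairing with $T$ and using Lemma~\ref{tight}.

Since $T\in\cB$, both marginals are dominated by a multiple of the mean of the measures $e^{-Qt}\sum_\gamma\operatorname{Dirac}(e^{-t}\gamma o)$. This mean is homogeneous. It is at most a constant times $dv$, as one sees by packing disjoint balls around the orbit points in a truncated sector. So our measure is $\int f(v)\alpha^0_v(g)\,dv$, for a normal positive map $\alpha^0$ satisfying \eqref{equiv}. By Lemma~\ref{irr}, the densities of both marginals are scalars. After normalization,
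\[
\alpha^0(1)=1,\qquad\int\alpha^0_v(g)\,dv=c_0\int g,\qquad 0<c_0<\infty .
\]

Let $\cA$ be the algebra of fields $X\in L^\infty(C;\cM)$ with $\sigma_\gamma X(v)=X(\gamma v)$. If $e',e''$ are fundamental for $\sigma$, then inserting $\sum_\gamma\sigma_\gamma(e'')=1$ gives
\[
\int\Tr(e'X^*X)\,dv=\int\Tr(e''XX^*)\,dv .
\]
Thus $\vartheta(X)=\int\Tr(e'X)\,dv$ is a faithful trace on $\cA$. It does not depend on $e'$, so it is $\sigma'$-invariant.

By Kadison's inequality the form $\vartheta(\alpha^0(g)^*\alpha^0(f))$ is bounded on $L^2(C)$. It is invariant under $\Gamma$ and the dilations, so it is given by a multiplier (Lemma~\ref{irr}). It therefore vanishes when $f$ and $g$ live in disjoint sectors. For such $f,g\ge0$ we conclude that $\alpha^0(f)\alpha^0(g)=0$. Hence $\alpha^0$ sends indicators of sectors to projections. Its restriction $\Phi$ to functions of degree zero is thus a homomorphism, and these functions lie in the multiplicative domain of $\alpha^0$.

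It remains to treat the height $h(v)=v_0$. For $\theta\in\R$, let $\cA_\theta$ consist of the $X\in\cA$ which commute with the image of $\Phi$ and satisfy
\[
X(rv)=r^{i\theta}X(v),\qquad\sigma'_\delta X=\Phi\bigl((h\circ\delta^{-1}/h)^{i\theta}\bigr)X .
\]
Then $\cA_\theta\cA_{\theta'}\subset\cA_{\theta+\theta'}$ and $\cA_\theta^*=\cA_{-\theta}$, while $\cA_0=\C$ by Lemma~\ref{irr}. So each nonzero $\cA_\theta$ is spanned by a unitary. The elements $\alpha^0(h^{i\theta})\in\cA_\theta$ tend strongly to $1$ as $\theta\to0$. Hence all $\cA_\theta$ are nonzero, and they define a continuous projective representation of $\R$. It lifts to a one-parameter unitary group $U_\theta\in\cA_\theta$.

Let $\alpha$ be the homomorphism on Borel functions which extends $\Phi$ and sends $h^{i\theta}$ to $U_\theta$. It satisfies \eqref{equiv}. Write $\alpha^0(h^{i\theta})=c(\theta)U_\theta$. The kernel $c(\theta-\theta')=U_\theta^*\alpha^0(h^{i(\theta-\theta')})U_{\theta'}$ is positive definite. So $c(\theta)=\int r^{i\theta}\,d\nu(r)$ for a probability measure $\nu$, and $\alpha^0_v(f)=\int\alpha_{rv}(f)\,d\nu(r)$. For $f\ge0$ this gives
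\[
c_0\int f=\int r^{-Q}\,d\nu(r)\cdot\int\alpha_v(f)\,dv .
\]
Thus $\int\alpha_v(f)\,dv=c_1\int f$ with $0<c_1<\infty$, and $\alpha$ is normal on $L^\infty(C)$. Replacing $\alpha_v$ by $\alpha_{rv}$ for a suitable fixed $r$, we get $c_1=1$.
\end{proof}

\subsection{Preservation of the Lorentz product}
Define an isometry $V\in\cM\ovt B(L^2(C))$ by
\[
V(\psi\otimes f)(v)=\alpha_v(f)\psi\qquad(\psi\in\cH_2,\ f\in L^2\cap L^\infty).
\]
It commutes with the dilations, and
\[
Vm_f=\alpha(f)V,\qquad\sigma_\gamma V=\kappa(\gamma)^{-1}V,\qquad\sigma'_\delta V=V\kappa(\delta).
\]
By Lemma~\ref{irr}, $1-VV^*$ is a multiplier. It commutes with $V$ and annihilates it, so \emph{$V$ is unitary}.

The formula
\[
\mathsf D_{v_1\dots v_j}(f_1\otimes\dots\otimes f_j)=\alpha_{v_1}(f_1)\cdots\alpha_{v_j}(f_j)
\]
defines an operator-valued distribution on $C^j$. Indeed, a test function is an absolutely convergent sum of elementary tensors, by a Fourier expansion. If $\Theta$ is an integral operator with a test function as its kernel, then $V\Theta V^*$ has kernel $\mathsf D_{vw}(\Theta)$. Integrating first in $v$ and then in $w$ gives
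\begin{equation}\label{hs}
\iint\|\mathsf D_{vw}(\Theta)\psi\|^2\,dv\,dw=\|\Theta\|_2^2\,\|\psi\|^2 .
\end{equation}
So $\mathsf D$, and this description of $V\Theta V^*$, extend to all $\Theta\in L^2(C\times C)$.

Call a real function $b\in C_c^\infty(0,\infty)$ \emph{admissible} if $\int b(r)r^{Q/2-1}\,dr=0$. Put
\[
R_bf(v)=\int_Cb(v\cdot w)f(w)\,dw,\qquad A_bf(p)=\int_Cb(p\cdot w)f(w)\,dw\quad(p\in\HH).
\]
We use the following consequences of the Plancherel formula for the horospherical transform \cite{H}. For admissible $b\ne0$, the operator $A_b\colon L^2(C)\to L^2(\HH)$ is bounded and has dense range. Moreover, $R_b$ is $I$ times a multiplier which is nonzero almost everywhere. That multiplier is the Mellin transform of $b$ times Harish-Chandra's $c$-function, whose pole at zero is cancelled by admissibility.

\begin{lemma}\label{two}
The unitary $V$ commutes with the commutant of $\kappa(G)$. For almost all $(v,w)$ and every test function $\Theta(v',w')$,
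\begin{equation}\label{lor}
\mathsf D_{vw}\bigl((v'\cdot w')\,\Theta\bigr)=(v\cdot w)\,\mathsf D_{vw}(\Theta).
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{irr}, applied to $V^*IVI^*$, gives $V^*IV=m\,I$ for a multiplier $m$ of modulus one. Hence $V^*R_bV=mR_b$.

The unitary dilations of $L^2(r^{Q-1}dr)$ act on $b$ as $D_r$ acts on $R_b$. Let $b'$ be the result of applying to $b$ the function $m$ of these dilations. Then $b'$ is smooth on $(0,\infty)$ and $\|b'\|=\|b\|$. Let $f,g$ be test functions supported in disjoint closed sectors. Then $m_f\,mR_b\,m_g$ has kernel $f(v')b'(v'\cdot w')g(w')$. This is clear when $m$ is the Fourier transform of a test function, and follows in general by bounded approximation of $m$.

Now compare the kernels in $\alpha(f)R_b\alpha(g)=Vm_f\,mR_b\,m_gV^*$. For $\Theta$ supported in $\{v'\cdot w'>0\}$ we get
\begin{equation}\label{bb}
b(v\cdot w)\,\mathsf D_{vw}(\Theta)=\mathsf D_{vw}\bigl(b'(v'\cdot w')\,\Theta\bigr).
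\end{equation}
Fix an admissible $b\ne0$. By \eqref{hs}, there is a pair $(v,w)$ with $v\cdot w>0$ for which \eqref{bb} holds for all rational dilates of $b$, and for which the support of $\mathsf D_{vw}$ contains a point with $v'\cdot w'>0$. At that point $b'(r\,v'\cdot w')=b(r\,v\cdot w)$ for all $r>0$. So $b'$ is a rescaling of $b$. Equality of norms gives $b'=b$, whence $m=1$. This proves the first assertion.

Now $V$ commutes with each $R_b$, so \eqref{bb} holds with $b'=b$ for all test functions $\Theta$. Any $b\in C_c^\infty(0,\infty)$ can be made admissible by a change at large values of the argument, which does not affect \eqref{bb} for given $v,w,\Theta$. Taking $b$ supported near $v\cdot w$ shows that $\mathsf D_{vw}$ is supported on $\{v'\cdot w'=v\cdot w\}$. Taking $b(r)=r$ near that value gives \eqref{lor}.
\end{proof}

By Hadamard's lemma, \eqref{lor} allows us to replace $v'\cdot w'$ by $v\cdot w$ inside any smooth function under $\mathsf D_{vw}$. Under $\mathsf D_{vuw}$ the same holds for the two \emph{adjacent} products $v'\cdot u'$ and $u'\cdot w'$.

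\section{Passage from the Cone to the Isometry Group}

\subsection{Operator-valued points of the hyperbolic space}

\begin{lemma}\label{points}
There is a normal unital $*$-homomorphism $\beta\colon L^\infty(\HH)\to L^\infty(\HH;\cM)$ with
\[
\sigma_\gamma\beta_p(f)=\beta_{\gamma p}(f),\qquad\sigma'_\delta\beta_p(f)=\beta_p(f\circ\delta^{-1}),
\]
which has the following property. For almost all $(p,q)$, the distribution $f\otimes g\mapsto\beta_p(f)\beta_q(g)$ is annihilated by the function $p'\cdot q'-p\cdot q$.
\end{lemma}

\begin{proof}
Fix an admissible $b\ne0$, and let $A=A_b$ have polar decomposition $W|A|$. By Lemma~\ref{two}, $V$ commutes with $|A|$. Hence $U=WVW^*$ is a unitary in $\cM\ovt B(L^2(\HH))$ with $UA=AV$. It has the same equivariance as $V$, and it commutes with all $G$-invariant operators on $L^2(\HH)$.

For $h\in C_c^\infty(C)$, consider the bounded functions
\[
\phi=Ah,\qquad\tilde\phi(p)=\int b(p\cdot u)\,\alpha_u(h)\,du .
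\]
Then $U(\psi\otimes\phi)=\tilde\phi\psi$. We claim that
\begin{equation}\label{mult}
Um_\phi U^*=m_{\tilde\phi}.
\end{equation}
Since $A$ has dense range, it suffices to prove $VA^*m_\phi AV^*=A^*m_{\tilde\phi}A$.

The operator $m_\phi A$ is Hilbert--Schmidt whenever $\phi\in L^2(\HH)$. So $A^*m_\phi A$ is Hilbert--Schmidt, as is each matrix coefficient of $A^*m_{\tilde\phi}A$ with respect to $\cH_2$. For $v\cdot w>0$ their kernels are
\[
X(v,w)=\int\mathsf k(v,u,w)\,h(u)\,du,\qquad Y(v,w)=\int\mathsf k(v,u,w)\,\alpha_u(h)\,du,
\]
where $\mathsf k(v,u,w)=\int_{\HH}b(p\cdot v)b(p\cdot u)b(p\cdot w)\,dp$. The last integral is over a compact set.

The function $\mathsf k$ is $G$-invariant and smooth in $u\in\R^{n+1}$. Write $u=a_1v+a_2w+z$ with $z$ orthogonal to $v$ and $w$. By Whitney's theorem on even functions, $\mathsf k$ is a smooth function of $v\cdot w$, $a_1$, $a_2$ and $|z|^2$. On the cone, $|z|^2=2a_1a_2\,v\cdot w$. Thus $\mathsf k=k(v\cdot w,v\cdot u,u\cdot w)$ with $k$ smooth where its first argument is positive.

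Let $f,g\in C_c^\infty(C)$ and $a\in C_c^\infty(0,\infty)$, and put $r=v\cdot w$. Then
\begin{align*}
a(r)\,\alpha_v(f)&Y(v,w)\alpha_w(g)\\
&=\int\mathsf D_{vuw}\bigl(a(r)\,k(r,v'\cdot u',u'\cdot w')\,f\otimes h\otimes g\bigr)\,du\\
&=\mathsf D_{vw}\Bigl(f\otimes g\int a(r)\,k(r,v'\cdot u',u'\cdot w')\,h(u')\,du'\Bigr)\\
&=\mathsf D_{vw}\bigl((f\otimes g)\,a(v'\cdot w')\,X\bigr).
\end{align*}
The first equality uses \eqref{lor} for the adjacent pairs. The second uses $\int\alpha_u(\cdot)\,du=\int(\cdot)$, which removes the middle factor. The third uses \eqref{lor} for the pair $(v,w)$, which has now become adjacent. Let $f$ and $g$ increase to $1$, and then let $a$ increase to $1$. By \eqref{hs} we get $Y=\mathsf D(X)$ almost everywhere. This proves \eqref{mult}.

The functions $\phi=Ah$ are dense in $L^2(\HH)$, so they generate $L^\infty(\HH)$. Thus $\beta(f)=Um_fU^*$ takes values in $L^\infty(\HH;\cM)$, and it has the stated equivariance. For $f\in C_c^\infty(\HH)$ we have $U(\psi\otimes f\phi)=\beta(f\phi)\psi$. Every test function is a finite sum of such products $f\phi$, so $U(\psi\otimes f)=\beta(f)\psi$ for all test functions.

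Finally, $U$ commutes with each integral operator $S$ whose kernel is a test function of $p\cdot q$. Compare the kernels in $\beta(f)S\beta(g)=Um_fSm_gU^*$, exactly as at the end of Lemma~\ref{two}. This gives the last assertion.
\end{proof}

\subsection{Commutativity}

\begin{proof}[Proof of Theorem~\ref{taut}]
Regard $\beta_p$ as a projection-valued measure on $\HH$. Let $x(p)=(x_0(p),\dots,x_n(p))$ be its commuting self-adjoint coordinates. By Fubini's theorem, choose a basis $p_0,\dots,p_n\in\HH$ of $\R^{n+1}$ such that, for almost every $p$, Lemma~\ref{points} applies to all pairs of distinct points among $p,p_0,\dots,p_n$.

For such a pair, $\beta_p(f)\beta_q(g)=0$ unless the supports of $f$ and $g$ contain points at distance $d(p,q)$. Hence the dense space $\cD\subset\cH_2$ of vectors with bounded spectral support is the same for all these points. It is invariant under all their coordinates. On $\cD$ we have
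\begin{equation}\label{gram}
\sum_i\epsilon_i\,x_i(p)\,x_i(q)=p\cdot q,\qquad\epsilon_0=1,\quad\epsilon_i=-1\ \ (i\ge1),
\end{equation}
also when $q=p$.

We shall use the following observation. Suppose that vectors $\psi_i\in\cD$ satisfy $\sum_i\epsilon_ix_i(p)\psi_i=0$. In the spectral representation of $\beta_p$, the vector $(\psi_i)$ is then pointwise orthogonal to a timelike vector. So $\sum_i\epsilon_i\|\psi_i\|^2\le0$, with equality only if all $\psi_i$ vanish. Likewise, if $(\psi_{ij})$ satisfies this condition in each index, then $\sum\epsilon_i\epsilon_j\|\psi_{ij}\|^2\ge0$, with equality only if all $\psi_{ij}$ vanish.

Let $p=\sum_lt_lp_l$ and $z=x(p)-\sum_lt_lx(p_l)$. By \eqref{gram}, $\sum\epsilon_ix_i(p_0)z_i=0$ and $\sum\epsilon_iz_i^2=0$. The observation gives $z=0$. So on $\cD$ the vector $x(p)$ agrees almost everywhere with a linear function of $p$.

The commutator $[x_i(p),x_j(p)]$ is then a quadratic function of $p$ which vanishes almost everywhere on $\HH$, hence identically. Put $A=x(p_l)$, $B=x(p_m)$ and $c_{ij}=[A_i,B_j]$. Polarization gives $c_{ij}=c_{ji}$. The components of $A$ commute with each other, as do those of $B$, and both $A\cdot B$ and $B\cdot A$ are scalars by \eqref{gram}. Therefore
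\begin{align*}
\sum_i\epsilon_iA_ic_{ij}&=\sum_i\epsilon_iA_i(A_jB_i-B_iA_j)=A_j(A\cdot B)-(A\cdot B)A_j=0,\\
\sum_j\epsilon_jB_jc_{ij}&=\sum_j\epsilon_jB_j(A_jB_i-B_iA_j)=(B\cdot A)B_i-B_i(B\cdot A)=0 .
\end{align*}
It follows that
\[
\sum_{i,j}\epsilon_i\epsilon_j\,c_{ij}^*c_{ij}=\sum_{i,j}\epsilon_i\epsilon_j\,(B_jA_i-A_iB_j)\,c_{ij}=0 .
\]
Apply the observation to $\psi_{ij}=c_{ij}\psi$, using the symmetry of $c$. We get $c_{ij}=0$ on $\cD$.

Each $B_j$ maps the spectral subspace of $\beta_{p_l}$ for a ball boundedly into that for a larger ball. Summing the exponential series on $\cD$, we see that $e^{itA_i}$ commutes with $B_j$, and then with $e^{it'B_j}$. So the spectral measures $\beta_{p_0},\dots,\beta_{p_n}$ commute.

Their joint spectral measure is carried by the tuples with the same mutual distances as $(p_0,\dots,p_n)$. Each such tuple is $(gp_0,\dots,gp_n)$ for a unique $g\in G$. We thus obtain a projection-valued measure $E$ on $G$ with values in $\cM$. By linearity,
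\[
\beta_p(f)=\int_Gf(gp)\,dE(g)\qquad\text{for almost every }p .
\]
This formula determines $E$, since it determines the matrix entries of $g$ as operators. The equivariance of $\beta$ now gives $\sigma_\gamma E(S)=E(S\gamma^{-1})$ and $\sigma'_\delta E(S)=E(\delta S)$. This proves Theorem~\ref{taut}, and with it Theorem~\ref{main}.
\end{proof}

\end{document}
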